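# Two-dimensional Artin groups that are not CAT(0)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that there is a two-dimensional Artin group on ten generators that does not act properly and cocompactly on a CAT(0) space of any dimension. The obstruction comes from periodic flats in the triangle Artin group $\mathrm{Art}_{244}$.

&nbsp;

Let $\Gamma$ be a finite simple graph with edges labelled by integers $m\geq 2$. Its Artin group has the presentation
$$\mathrm{Art}_\Gamma=\langle V(\Gamma)\mid (s,t)_m=(t,s)_m \text{ for each edge } st \text{ labelled } m\rangle,$$
where $(s,t)_m=sts\cdots$ has $m$ letters. It is *two-dimensional* if $\Gamma$ has an edge and the labels $M,N,P$ of every triangle satisfy $\frac1M+\frac1N+\frac1P\leq 1$. A group is *CAT(0)* if it acts properly and cocompactly by isometries on a proper CAT(0) space.

Charney asked which Artin groups are CAT(0) [Cha, Problem 4]. A recent preprint of OpenAI constructs one that is not [OAI26]. That group has 116 generators and contains the braid group on 40 strands, so its cohomological dimension is at least 39. This leaves open whether all two-dimensional Artin groups are CAT(0). We show that they are not.

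**Theorem A.** *Let $\mathrm{Art}_\Gamma$ be two-dimensional. Suppose that $\Gamma$ contains a vertex $b$ and a cycle $C$ of odd length such that*

1. *every edge of $C$ lies in a $4$-cycle all of whose edges are labelled $2$,*
2. *every vertex of $C$ is joined to $b$ by an edge labelled $4$, and*
3. *every vertex of $C$ is joined to $b$ by a path with odd labels.*

*Then $\mathrm{Art}_\Gamma$ is not CAT(0).*

Let $\Gamma_0$ be the graph with vertices $b$, $d$ and $v_i$ for $i\in\mathbb Z/8$, and with the following edges:

- $v_iv_{i+1}$ and $v_iv_{i+4}$, labelled $2$,
- $bv_i$, labelled $4$,
- $db$ and $dv_i$, labelled $5$.

**Corollary B.** *The Artin group $\mathrm{Art}_{\Gamma_0}$ is two-dimensional, has ten generators, and is not CAT(0).*

The dimension is the smallest possible, since Artin groups of dimension one are free.

Many two-dimensional Artin groups are known to be CAT(0). Brady and McCammond proved this when $\Gamma$ has no triangles, and when $\Gamma$ is a triangle with labels at least $3$ [BM00]. Haettel proved it when all labels are at least $5$ [Hae22]. Brady and Crisp found two-dimensional Artin groups that act properly and cocompactly on a three-dimensional CAT(0) complex but on no two-dimensional one [BC02]. Every two-dimensional Artin group is metrically systolic [HO19], so Corollary B also gives a metrically systolic group that is not CAT(0).

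We work with the splitting of $\mathrm{Art}_{244}$ as an HNN extension of free groups. It is due to Squier [Squ87], and we use it in the form given by Jankiewicz [Jan21], who extended it to other triangle Artin groups. The splitting serves to check some relations among commuting elements that are not visible in the standard presentation. It also tells apart some of the flats that they span. In a CAT(0) action, the relations force certain angles between these elements to be small, while cycles of flats force them to be large. Under the assumptions of Theorem A the two requirements are incompatible.

Both kinds of constraint have a history. Translation lengths of commuting elements were used as obstructions by Gersten [Ger94] and Kapovich–Leeb [KL96], and were studied for the braid group on four strands by Crisp–Paoluzzi [CP05]. Cycles of sectors with total angle less than $2\pi$ were used by Crisp [Cri02] for two-dimensional spaces. The closest work is [OAI26], which combines the two constraints in arbitrary dimension, and we follow that general plan. There the angles in $\mathrm{Art}_{333}$ are made small by attaching large braid groups, which is impossible in dimension two. Here the extra flats of $\mathrm{Art}_{244}$ take over that role.

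**Organization.** Section 1 contains background and an inequality for cycles of flats. In Section 2 we construct relations and cycles of flats in $\mathrm{Art}_{244}$. In Section 3 we show that the resulting system has no solution, and deduce Theorem A and Corollary B.

## 1. Background

### 1.1. Artin groups

We use three standard facts.

- A subset $S\subseteq V(\Gamma)$ generates a copy of the Artin group of the induced subgraph, and $\langle S\rangle\cap\langle S'\rangle=\langle S\cap S'\rangle$ [vdL83].
- A two-dimensional Artin group has a finite classifying space of dimension $2$ [CD95a], [CD95b].
- If $st$ is an edge with odd label $m$, then $s$ and $t$ are conjugate by $(s,t)_m$.

### 1.2. Translation lengths and angles

For the rest of this section, $G$ is a group of cohomological dimension at most $2$ acting properly and cocompactly by isometries on a proper CAT(0) space $X$. Since $G$ is torsion-free, every $g\neq1$ is a hyperbolic isometry [BH99, II.6.10]. We write $|g|>0$ for its translation length and $g^+\in\partial X$ for its attracting point.

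We call $(g,h)$ a *flat pair* if $\langle g,h\rangle\cong\mathbb Z^2$. By the Flat Torus Theorem [BH99, II.7.1], this subgroup acts cocompactly by translations on a flat plane in $X$. Let $\angle(g,h)$ be the angle between the translation vectors of $g$ and $h$, which is also the Tits angle between $g^+$ and $h^+$. It is convenient to work with
$$\delta(g,h)=\tfrac\pi2-\angle(g,h)\in\left(-\tfrac\pi2,\tfrac\pi2\right).$$
This number is symmetric in $g$ and $h$ and invariant under simultaneous conjugation. It satisfies $\delta(g^{-1},h)=-\delta(g,h)$.

**Lemma 1.1.** *Suppose that $g^k=h_1\cdots h_n$, where each $(g,h_j)$ is a flat pair. Then*
$$k|g|=\sum_j|h_j|\sin\delta(g,h_j).$$

*Proof.* The union of the axes of $g$ splits as $Y\times\mathbb R$. The centralizer of $g$ preserves this splitting and acts on $\mathbb R$ by translations [BH99, II.6.8]. This defines a homomorphism from the centralizer to $\mathbb R$ that sends $g$ to $|g|$. A flat of $\langle g,h_j\rangle$ is a union of axes of $g$, so $h_j$ is sent to $|h_j|\cos\angle(g,h_j)$. ∎

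### 1.3. Cycles of flats

A *cycle of flats* in a group is a cyclic sequence $g_1,\dots,g_n$ such that

- each $(g_j,g_{j+1})$ is a flat pair, and
- at least one of the subgroups $H_j=\langle g_j,g_{j+1}\rangle$ is commensurable with none of the other $n-1$.

Here two subgroups are commensurable if their intersection has finite index in both.

**Theorem 1.2** (Geoghegan–Ontaneda [GO07]). *Suppose that a group $G$ acts properly and cocompactly on a proper CAT(0) space $X$ with nonempty boundary. Then the covering dimension $r$ of $\partial X$ is finite, and $H^{r+1}(G;\mathbb ZG)\neq0$.*

In our setting this gives $\dim\partial X\leq1$, whatever the dimension of $X$.

**Proposition 1.3.** *Let $g_1,\dots,g_n$ be a cycle of flats in $G$. For all signs $\varepsilon_j=\pm1$ with $\varepsilon_1\cdots\varepsilon_n=1$, we have*
$$\sum_j\varepsilon_j\,\delta(g_j,g_{j+1})\leq(n-4)\frac\pi2 .$$

*Proof.* Inverting $g_j$ changes the signs of two consecutive terms, and every allowed choice of signs arises from such changes. So it suffices to prove that $\sum_j\angle(g_j,g_{j+1})\geq2\pi$.

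Let $E_j$ be a flat of $H_j$, and let $I_j\subset\partial E_j$ be the shorter arc from $g_j^+$ to $g_{j+1}^+$. These arcs form a loop $\lambda$ of Tits length $\sum_j\angle(g_j,g_{j+1})$. Suppose that this length is less than $2\pi$. Then $\lambda$ lies in a ball of radius less than $\pi$ in the Tits boundary, which is CAT(1). Hence $\lambda$ is null-homotopic there [BH99, II.9.13, II.1.4]. The identity map from the Tits boundary to $\partial X$ is continuous [BH99, II.9.7], so $\lambda$ is null-homotopic in $\partial X$.

Assume that $H_1$ is commensurable with no other $H_j$. We claim that $\partial E_1\cap\partial E_j$ has at most two points for $j\neq 1$. Let $\xi$ be a point of this intersection and fix $p\in X$. The two flats contain asymptotic rays to $\xi$. So there are $h_i\in H_1$ and $h_i'\in H_j$ such that $h_ip\to\xi$ and $d(h_ip,h_i'p)$ is bounded. By properness, we can pass to a subsequence on which $h_i^{-1}h_i'$ is constant. Then $h_ih_1^{-1}=h_i'h_1'^{-1}$ lies in $H_1\cap H_j$. This group is cyclic, so it is infinite cyclic and $\xi$ is an endpoint of an axis of its generator. The claim follows.

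Thus $I_1$ contains a nondegenerate closed subarc $J$ that misses all the other $I_j$. Collapsing the complement of the interior of $J$ gives a continuous map $\bigcup_j I_j\to S^1$ under which $\lambda$ has degree $\pm1$. Since $\dim\partial X\leq1$, every map from a closed subset of $\partial X$ to $S^1$ extends to $\partial X$ [HW41, Theorem VI.4]. So $\lambda$ is not null-homotopic in $\partial X$, a contradiction. ∎

**Corollary 1.4.** *In a cycle of flats of length $4$, all four numbers $\delta_j=\delta(g_j,g_{j+1})$ vanish.*

*Proof.* If $(\varepsilon_j)$ has product $1$, then so does $(-\varepsilon_j)$. Hence $\sum_j\varepsilon_j\delta_j=0$ for all such signs, and these sign vectors span $\mathbb R^4$. ∎

## 2. Flats in $\mathrm{Art}_{244}$

In this section we study the group
$$T=\mathrm{Art}_{244}=\langle a,b,c\mid abab=baba,\ cbcb=bcbc,\ ac=ca\rangle .$$
We recall its splitting, verify some relations, and then construct six cycles of flats.

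### 2.1. The splitting

Set $x=ab$ and $y=cb$. Substituting $a=xb^{-1}$ and $c=yb^{-1}$ gives
$$T=\langle x,y,b\mid bx^2b^{-1}=x^2,\ \ by^2b^{-1}=y^2,\ \ b\,x^{-1}y\,b^{-1}=yx^{-1}\rangle. \tag{$*$}$$

**Theorem 2.1** ([Squ87], [Jan21, Section 3.2]). *Presentation $(*)$ expresses $T$ as an HNN extension of the free group $F=\langle x,y\rangle$, with stable letter $b$, along the index two subgroup $\langle x^2,y^2,x^{-1}y\rangle$.*

In particular, $F$ embeds in $T$. There is also a homomorphism
$$q:T\to\langle\sigma\mid\sigma^2\rangle*\langle t\rangle,\qquad q(x)=q(y)=\sigma,\quad q(b)=t .$$

### 2.2. Relations

The stable letter fixes $x^2$ and $y^2$. We are interested in its action on $xy$. Define
$$e=(xy)^{-1},\qquad e'=(yx)^{-1},\qquad z=(eb)^2,\qquad z'=(e'b)^2,$$
$$\hat a=b^{-1}ab,\qquad w=(acb)^{-2}.$$
The automorphism of $T$ that exchanges $a$ and $c$ also exchanges $x$ with $y$, $e$ with $e'$, and $z$ with $z'$. It fixes $b$ and $w$. We use this symmetry only for algebraic identities, since it need not preserve translation lengths.

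**Lemma 2.2.** *The following identities hold in $T$:*
$$x^2=a\cdot b\cdot a\cdot b,\qquad y^2=c\cdot b\cdot c\cdot b,\qquad z=e\cdot b\cdot e\cdot b,$$
$$b^2=x^2\cdot y^2\cdot z,\qquad a=x^2\cdot e'\cdot c,\qquad c=y^2\cdot e\cdot a,\qquad e=z\cdot\hat a\cdot c .$$
*In these identities, respectively, the elements $x^2,y^2,z,b,a,c,e$ commute with every factor on the right. Moreover,*

1. *the pair $(a,e')$ is conjugate to $(\hat a,e)$,*
2. *the triple $(b,e',z')$ is conjugate to $(b,e,z)$, and*
3. *$czc^{-1}=az'a^{-1}=w$.*

*Proof.* The statements about $x^2$ and $y^2$ follow from the Artin relations.

By $(*)$ we have
$$b(xy)b^{-1}=b(x^2\cdot x^{-1}y)b^{-1}=x^2yx^{-1}=x^2(yx)x^{-2}.$$
So $x^{-2}b$ conjugates $e$ to $e'$. It commutes with $b$, which proves (2). The same formula gives
$$z^{-1}=(b^{-1}xy)^2=b^{-2}\,(bxyb^{-1})\,xy=b^{-2}x^2y^2 .$$
Hence $b^2=x^2y^2z$, and $z$ commutes with $b$. Since $z$ also commutes with $eb$, it commutes with $e$.

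Next, $xy=a\cdot bcb=ac^{-1}y^2$. So $e$ commutes with $c$, and $c=y^2ea$. By symmetry, $e'$ commutes with $a$, and $a=x^2e'c$.

We have $y^{-1}ay=\hat a$ and $y^{-1}e'y=e$. This proves (1), and shows that $\hat a$ commutes with $e$. Since $abc=e^{-1}b^{-1}$, we get $z\hat ac=ebe\cdot abc=e$.

Finally, $z^{-1}=\hat ace^{-1}$. Using $b^{-1}abab=aba$, we obtain
$$cz^{-1}c^{-1}=c\hat ae^{-1}=c\cdot b^{-1}abab\cdot cb=(acb)^2 .$$
This and the symmetry give (3). ∎

**Remark 2.3.** The group $T$ has finite index in the mapping class group of the sphere with five punctures [All02], [CC05]. From that viewpoint, the identities above are lantern relations, and the cycles below are pentagons and hexagons in the curve complex. We do not use this description.

### 2.3. Cycles of flats

In the abelianization $\mathbb Z^3$ of $T$, with basis $a,b,c$, we have
$$x^2=(2,2,0),\qquad y^2=(0,2,2),\qquad e=-(1,2,1),\qquad z=-(2,2,2).$$
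So each of the nine commuting pairs below has independent images, and is a flat pair. When $T$ is a subgroup of a group $G$ as in Section 1.2, we write
$$\alpha_1=\delta(a,x^2),\qquad\beta_1=\delta(b,x^2),\qquad\gamma_1=\delta(\hat a,e),$$
$$\alpha_2=\delta(c,y^2),\qquad\beta_2=\delta(b,y^2),\qquad\gamma_2=\delta(c,e),$$
$$\alpha=\delta(e,z),\qquad\beta=\delta(b,z),\qquad\theta=\delta(a,c).$$

**Proposition 2.4.** *The following sequences are cycles of flats, with the indicated values of $\delta$ on consecutive pairs.*

| | cycle | values of $\delta$ |
|---|---|---|
| (C1) | $a,\ x^2,\ b,\ y^2,\ c$ | $\alpha_1,\beta_1,\beta_2,\alpha_2,\theta$ |
| (C2) | $b,\ x^2,\ \hat a,\ e,\ z$ | $\beta_1,\alpha_1,\gamma_1,\alpha,\beta$ |
| (C3) | $b,\ y^2,\ c,\ e,\ z$ | $\beta_2,\alpha_2,\gamma_2,\alpha,\beta$ |
| (C4) | $z,\ e,\ c,\ a,\ beb^{-1}$ | $\alpha,\gamma_2,\theta,\gamma_1,\alpha$ |
| (C5) | $b,\ z,\ e,\ w,\ e',\ z'$ | $\beta,\alpha,\alpha,\alpha,\alpha,\beta$ |
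| (C6) | $x^2,\ b,\ y^2,\ cbc^{-1},\ w,\ aba^{-1}$ | $\beta_1,\beta_2,\beta_2,\beta,\beta,\beta_1$ |

*Proof.* Each consecutive pair is conjugate to the pair that defines the indicated number, up to order. In (C1)–(C4) the conjugator is a power of $b$. In (C5) and (C6) we use Lemma 2.2(2) and (3), together with the fact that $c$ commutes with $e$ and $y^2$, and $a$ commutes with $e'$ and $x^2$.

It remains to find, in each cycle, a subgroup commensurable with none of the others. Commensurable subgroups span the same plane in the abelianization tensored with $\mathbb Q$. The nine pairs span six distinct planes, and the only coincidences are
$$(a,x^2)\text{ with }(b,x^2),\qquad(c,y^2)\text{ with }(b,y^2),\qquad(e,z)\text{ with }(b,z).$$
So we can take $\langle a,c\rangle$ in (C1) and (C4), $\langle\hat a,e\rangle$ in (C2), and $\langle c,e\rangle$ in (C3).

For the two hexagons we use the splitting. We have
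$$q(x^2)=q(e)=q(e')=1,\quad q(z)=q(z')=t^2,\quad q(w)=\sigma t^2\sigma,\quad q(aba^{-1})=\sigma t\sigma .$$

In (C6) take $\langle x^2,b\rangle$. The only other subgroup that spans the same plane is $\langle aba^{-1},x^2\rangle$. Their images $\langle t\rangle$ and $\langle\sigma t\sigma\rangle$ under $q$ are infinite and intersect trivially, so they are not commensurable.

In (C5) take $\langle e,w\rangle$. Its image under $q$ is $\langle\sigma t^2\sigma\rangle$. The images of the other subgroups lie in $\langle t\rangle$, except for that of $\langle w,e'\rangle$. The groups $\langle e,w\rangle$ and $\langle w,e'\rangle$ meet $\ker q$ in $\langle xy\rangle$ and $\langle yx\rangle$. These intersect trivially in the free group $F$, so the two groups are not commensurable. ∎

## 3. Angles

In this section we prove Theorem A. We first turn the results of Section 2 into equations and inequalities. We then reduce these to an estimate in three variables, which is proved in Section 3.3.

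### 3.1. Equations and inequalities

Let $T\leq G$, with $G$ as in Section 1.2. Until the end of Section 3.2 we assume that
$$|a|=|b|=|c|=1\qquad\text{and}\qquad\theta=0 .$$
Put $k=|z|/2$ and $l=|e|$. For $i=1,2$ put
$$P_i=1-2\sin\alpha_i(\sin\alpha_i+\sin\beta_i),\qquad R_i=1-2\sin\beta_i(\sin\alpha_i+\sin\beta_i).$$

**Lemma 3.1.** *For $i=1,2$ we have $\sin\alpha_i+\sin\beta_i>0$, and*
$$l\sin\gamma_i=P_i,\qquad 2k\sin\beta=R_1+R_2, \tag{1}$$
$$k=\sin\beta+l\sin\alpha,\qquad l=2k\sin\alpha+\sin\gamma_1+\sin\gamma_2. \tag{2}$$

*Proof.* Apply Lemma 1.1 to the identities of Lemma 2.2. Those for $x^2$ and $y^2$ give
$$|x^2|=2(\sin\alpha_1+\sin\beta_1),\qquad|y^2|=2(\sin\alpha_2+\sin\beta_2).$$
Those for $a$, $c$ and $b^2$ then give (1), where for $a$ we use Lemma 2.2(1). Those for $z$ and $e$ give (2). ∎

**Lemma 3.2.** *We have*
$$|\alpha_1|+|\beta_1|+|\alpha_2|+|\beta_2|\leq\tfrac\pi2, \tag{3}$$
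$$\alpha_i+\beta_i+\gamma_i+\alpha+\beta\leq\tfrac\pi2\quad(i=1,2), \tag{4}$$
$$2|\alpha|+|\gamma_1|+|\gamma_2|\leq\tfrac\pi2, \tag{5}$$
$$2|\alpha|+|\beta|\leq\tfrac\pi2, \tag{6}$$
$$|\beta_1|+|\beta_2|+|\beta|\leq\tfrac\pi2. \tag{7}$$

*Proof.* Apply Proposition 1.3 to the cycles of Proposition 2.4. The cycles (C1) and (C4) have a term $\theta=0$, so the other four signs are arbitrary. This gives (3) and (5). The cycles (C2) and (C3), with all signs positive, give (4). In (C5) and (C6) every value appears an even number of times, so we may take absolute values. Dividing by two gives (6) and (7). ∎

### 3.2. Reduction to three variables

Let
$$\kappa=\frac{16-8\sqrt2}{\pi}=1.4916\ldots$$
The following elementary estimate is proved in Section 3.3.

**Lemma 3.3.** *Let $\alpha,\gamma,k$ be real numbers with $|\alpha|<\frac\pi4$, $\ 0\leq\gamma\leq\frac\pi4-|\alpha|$ and $k\geq1-\frac1{\sqrt2}$. Put*
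$$s=k\cos2\alpha-2\sin\gamma\sin\alpha,\qquad H=2\sin^2\gamma+k^2\cos2\alpha .$$
*Suppose that $s\leq\cos2\alpha$, that $\sin\gamma+k\sin\alpha>0$, and that $H\geq2\sqrt2-2$. Then*
$$\kappa(\gamma+\alpha+s)-H>0.35 .$$

**Proposition 3.4.** *Under the assumptions of Section 3.1, we have $|\alpha_i|+|\beta_i|>\frac\pi4$ for at least one $i$.*

*Proof.* Suppose that $|\alpha_i|+|\beta_i|\leq\frac\pi4$ for both $i$.

*Step 1. Bounds on $P_i$ and $R_i$.* Let $\eta=\frac\pi4-|\beta_i|$, so that $|\alpha_i|\leq\eta$. Then
$$\begin{aligned}R_i&\geq\sin2\eta-2\sin\eta\,\sin(\tfrac\pi4-\eta)\\&=\sin\eta\,\big((2-\sqrt2)\cos\eta+\sqrt2\sin\eta\big)\\&\geq(2-\sqrt2)\sin\eta\,(\cos\eta+\sin\eta).\end{aligned}$$
The derivative of $\sin\eta\,(\cos\eta+\sin\eta)$ is $\cos2\eta+\sin2\eta$, which is at least $1$ on $[0,\frac\pi4]$. Hence
$$R_i\geq(2-\sqrt2)\left(\tfrac\pi4-|\beta_i|\right)\geq0. \tag{8}$$
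Exchanging the roles of $\alpha_i$ and $\beta_i$ gives $P_i\geq0$. By (1), the numbers $\gamma_1,\gamma_2,\beta$ are nonnegative.

Let $\rho_i=\alpha_i+\beta_i$. Since $\sin\alpha_i+\sin\beta_i>0$, we have $0<\rho_i\leq\frac\pi4$ and $\sin\alpha_i+\sin\beta_i\leq2\sin\frac{\rho_i}2$. Therefore
$$P_i+R_i=2-2(\sin\alpha_i+\sin\beta_i)^2\geq4\cos\rho_i-2\geq2-\kappa\rho_i. \tag{9}$$
The last inequality holds by concavity, since it is an equality at $0$ and at $\frac\pi4$.

*Step 2. Averaging.* Define $\gamma\in[0,\frac\pi2)$ by $2\sin\gamma=\sin\gamma_1+\sin\gamma_2$. By concavity, $2\gamma\leq\gamma_1+\gamma_2$. So (5) gives $\gamma\leq\frac\pi4-|\alpha|$.

Define $s$ and $H$ by the formulas of Lemma 3.3. The equations (2) give
$$l=2(\sin\gamma+k\sin\alpha),\qquad\sin\beta=s .$$
In particular $\sin\gamma+k\sin\alpha>0$, and (6) gives $s\leq\cos2\alpha$. By (1),
$$\tfrac12(P_1+P_2+R_1+R_2)=l\sin\gamma+k\sin\beta=H .$$
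With $\rho=\frac12(\rho_1+\rho_2)$, inequality (9) now reads
$$H\geq2-\kappa\rho\geq2\sqrt2-2. \tag{10}$$
If $|\alpha|=\frac\pi4$, then $\gamma=0$ and $H=0$, contrary to (10). So $|\alpha|<\frac\pi4$.

*Step 3. A lower bound on $k$.* Suppose first that $\beta=0$. By (1) and (8) we have $|\beta_i|=\frac\pi4$ for both $i$. Hence $\alpha_i=0$ and $P_i=1$, so $l\sin\gamma=1$.

By (2) we have $k=l\sin\alpha$, so $\alpha>0$. We also get $l\cos2\alpha=2\sin\gamma$. Multiplying by $\sin\gamma$ gives
$$\cos2\alpha=2\sin^2\gamma\leq2\sin^2(\tfrac\pi4-\alpha)=1-\sin2\alpha .$$
This is false for $0<\alpha<\frac\pi4$.

Thus $\beta>0$. By (1), (8) and (7),
$$2k\sin\beta\geq(2-\sqrt2)\left(\tfrac\pi2-|\beta_1|-|\beta_2|\right)\geq(2-\sqrt2)\beta .$$
So $k\geq1-\frac1{\sqrt2}$.

*Step 4. The contradiction.* We have verified all the assumptions of Lemma 3.3, so $\kappa(\gamma+\alpha+s)-H>0.35$.

On the other hand, averaging the two inequalities (4) and using $s=\sin\beta\leq\beta$ gives $\gamma+\alpha+s\leq\frac\pi2-\rho$. Together with (10), this yields
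$$\kappa(\gamma+\alpha+s)-H\leq\kappa\tfrac\pi2-2=6-4\sqrt2<0.344 .$$
This is a contradiction. ∎

### 3.3. Proof of Lemma 3.3

Write $D=\kappa(\gamma+\alpha+s)-H$ and $u=\cos2\alpha>0$. Then
$$D=f(\gamma)+u\,k(\kappa-k),\qquad\text{where}\quad f(\gamma)=\kappa(\gamma+\alpha)-2\sin^2\gamma-2\kappa\sin\gamma\sin\alpha .$$
Let $k_0=1-\frac1{\sqrt2}$ and $m=k_0(\kappa-k_0)=0.3511\ldots$. Since $u=1-2\sin^2\alpha$ and $2m<0.71$, we have the implication
$$f(\gamma)\geq0.71\sin^2\alpha\quad\Longrightarrow\quad f(\gamma)+um\geq m>0.35. \tag{11}$$

**Case 1: $\alpha\geq0$.** Let $\tau=\frac\pi4-\alpha$, so that $\gamma\in[0,\tau]$. On this interval we have $\cos2\gamma\geq\sin2\alpha\geq\sin\alpha$.

The assumption $s\leq u$ says that $k\leq k_1$, where $k_1=1+2\sin\gamma\sin\alpha/u$. Since $D$ is concave in $k$, it suffices to bound its values at $k_0$ and at $k_1$.

*The value at $k_0$.* The function $f$ is concave on $[0,\tau]$, because $f''=-4\cos2\gamma+2\kappa\sin\gamma\sin\alpha\leq0$. At the endpoints we have $f(0)=\kappa\alpha$ and
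$$f(\tau)=3-2\sqrt2-\left(\tfrac\kappa{\sqrt2}-1\right)\sin2\alpha+\sqrt2\,\kappa\sin^2\alpha .$$
Since $3-2\sqrt2>0.17$ and $\frac\kappa{\sqrt2}-1<0.06$, both values are at least $\sin^2\alpha$. So (11) applies.

*The value at $k_1$.* This value is
$$D_1(\gamma)=\kappa(\gamma+\alpha)+(\kappa-1)u-4\sin\gamma\sin\alpha-\frac{2\sin^2\gamma}{u}.$$
It is concave on $[0,\tau]$, because $D_1''=4\sin\gamma\sin\alpha-4\cos2\gamma/u\leq0$. At one endpoint,
$$D_1(0)=\kappa-1+\kappa\alpha-2(\kappa-1)\sin^2\alpha\geq\kappa-1>0.49 .$$
At the other, using $u=\sin2\tau$, we get
$$D_1(\tau)=4-2\sqrt2-4\sin\tau\sin\alpha-\tan\tau\sin^2\tau-(\tfrac32-\kappa)\sin2\tau .$$
We have $4\sin\tau\sin\alpha\leq4\tau\alpha=\pi\tau-4\tau^2$. We also have $\tan\tau\leq4\tau/\pi$ and $\sin^2\tau\leq\tau/\sqrt2$, so $\tan\tau\sin^2\tau\leq0.91\tau^2$. Therefore
$$D_1(\tau)\geq1.171-(\pi\tau-3.09\tau^2)-0.01\geq1.161-\frac{\pi^2}{12.36}>0.36 .$$

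**Case 2: $\alpha<0$.** Let $\varphi=-\alpha$. By assumption $\sin\gamma>k\sin\varphi$, so
$$u\geq s=ku+2\sin\gamma\sin\varphi\geq k(u+2\sin^2\varphi)=k .$$
Thus $k_0\leq k\leq u\leq1$. By concavity, $k(\kappa-k)\geq m$.

*Suppose that $\gamma\geq\varphi$.* We have
$$f(\gamma)=\kappa(\gamma-\varphi)-2\sin\gamma\,(\sin\gamma-\sin\varphi)+(2\kappa-2)\sin\gamma\sin\varphi .$$
Since $2\sin\gamma\leq\sqrt2<\kappa$, the sum of the first two terms is nonnegative. The third term is at least $0.98\sin^2\varphi$. So (11) applies.

*Suppose that $\gamma<\varphi$.* Then $\gamma\leq\frac\pi8$, and so $2\sin^2\gamma<0.293$. We also have $2\sin^2\gamma\leq1-u$. From
$$0.828<H=2\sin^2\gamma+k^2u\leq2\sin^2\gamma+u^3$$
we first get $u>0.8$, and then $u-u^3<0.172$. The function $u-u^3$ is decreasing on $[0.8,1]$ and exceeds $0.18$ at $u=0.89$. Hence $u>0.89$, and so $\varphi<0.24$.

Next, $k^2u>0.828-(1-u)$, so $k^2>1-0.172/u>0.8$. Hence $0.89<k\leq1$, which gives $k(\kappa-k)>0.49$.

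Finally, $\gamma\geq\sin\gamma>k\sin\varphi\geq0.88\varphi$. Since $\sin\gamma\leq\kappa\sin\varphi$, we get
$$f(\gamma)\geq\kappa(\gamma-\varphi)\geq-0.12\,\kappa\varphi>-0.05 .$$
Therefore $D>-0.05+0.89\cdot0.49>0.38$. ∎

### 3.4. Proofs of the main results

*Proof of Theorem A.* Suppose that $G=\mathrm{Art}_\Gamma$ is CAT(0). By Section 1.1, it has cohomological dimension at most $2$, so Section 1.2 applies to it.

By assumption (3), all vertices of $C$ are conjugate to $b$. After rescaling the metric, they and $b$ all have translation length $1$.

Let $ac$ be an edge of $C$. By assumption (1), it lies in a $4$-cycle with all labels $2$. The four edges of this $4$-cycle generate copies of $\mathbb Z^2$, and any two of these have cyclic or trivial intersection. So the four vertices form a cycle of flats, and $\delta(a,c)=0$ by Corollary 1.4.

By assumption (2), the elements $a,b,c$ generate a copy of $\mathrm{Art}_{244}$. Thus the assumptions of Section 3.1 hold for every edge $ac$ of $C$.

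For a vertex $v$ of $C$, put
$$\omega(v)=\big|\delta\big(v,(vb)^2\big)\big|+\big|\delta\big(b,(vb)^2\big)\big| .$$
For an edge $ac$ of $C$, we have $\omega(a)=|\alpha_1|+|\beta_1|$ and $\omega(c)=|\alpha_2|+|\beta_2|$. By inequality (3), at most one of these exceeds $\frac\pi4$. By Proposition 3.4, at least one does. So every edge of $C$ has exactly one endpoint with $\omega>\frac\pi4$. This is impossible, since $C$ has odd length. ∎

*Proof of Corollary B.* The subgraph of $\Gamma_0$ spanned by the $v_i$ has no triangles, because no three elements of $\{1,-1,4\}$ sum to $0$ in $\mathbb Z/8$, even with repetition. So every triangle of $\Gamma_0$ has labels $(2,4,4)$, $(2,5,5)$ or $(4,5,5)$, and $\mathrm{Art}_{\Gamma_0}$ is two-dimensional.

Let $C$ be the cycle $v_0v_1v_2v_3v_4$. Every edge labelled $2$ lies in one of the $4$-cycles $v_iv_{i+1}v_{i+5}v_{i+4}$. Each $v_i$ is joined to $b$ by an edge labelled $4$, and by the path $v_i\,d\,b$ with labels $5$. So Theorem A applies. ∎

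### 3.5. Summary and remaining cases

Two-dimensional Artin groups are CAT(0) when $\Gamma$ has no triangles [BM00] or has all labels at least $5$ [Hae22]. They are not CAT(0) when $\Gamma$ contains $\Gamma_0$ as a labelled subgraph, by Theorem A.

Our argument needs edges labelled $2$. It also uses that translation lengths are invariant under conjugation by the whole group, so it does not apply to finite index subgroups. We leave the following questions open.

**Question 3.5.** Is every Artin group with all labels at least $3$ a CAT(0) group?

**Question 3.6.** Does $\mathrm{Art}_{\Gamma_0}$ have a finite index subgroup that is CAT(0)?

## References

[All02] D. Allcock, *Braid pictures for Artin groups*, Trans. Amer. Math. Soc. 354 (2002).

[BC02] N. Brady and J. Crisp, *Two-dimensional Artin groups with CAT(0) dimension three*, Geom. Dedicata 94 (2002).

[BH99] M. Bridson and A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.

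[BM00] T. Brady and J. McCammond, *Three-generator Artin groups of large type are biautomatic*, J. Pure Appl. Algebra 151 (2000).

[CC05] R. Charney and J. Crisp, *Automorphism groups of some affine and finite type Artin groups*, Math. Res. Lett. 12 (2005).

[CD95a] R. Charney and M. Davis, *The $K(\pi,1)$-problem for hyperplane complements associated to infinite reflection groups*, J. Amer. Math. Soc. 8 (1995).

[CD95b] R. Charney and M. Davis, *Finite $K(\pi,1)$s for Artin groups*, in Prospects in Topology, Ann. of Math. Stud. 138, 1995.

[Cha] R. Charney, *Problems related to Artin groups*, problem list.

[CP05] J. Crisp and L. Paoluzzi, *On the classification of CAT(0) structures for the 4-string braid group*, Michigan Math. J. 53 (2005).

[Cri02] J. Crisp, *On the CAT(0) dimension of 2-dimensional Bestvina–Brady groups*, Algebr. Geom. Topol. 2 (2002).

[Ger94] S. Gersten, *The automorphism group of a free group is not a CAT(0) group*, Proc. Amer. Math. Soc. 121 (1994).

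[GO07] R. Geoghegan and P. Ontaneda, *Boundaries of cocompact proper CAT(0) spaces*, Topology 46 (2007).

[Hae22] T. Haettel, *XXL type Artin groups are CAT(0) and acylindrically hyperbolic*, Ann. Inst. Fourier 72 (2022).

[HO19] J. Huang and D. Osajda, *Metric systolicity and two-dimensional Artin groups*, Math. Ann. 374 (2019).

[HW41] W. Hurewicz and H. Wallman, *Dimension theory*, Princeton University Press, 1941.

[Jan21] K. Jankiewicz, *Splittings of triangle Artin groups*, arXiv preprint, 2021.

[KL96] M. Kapovich and B. Leeb, *Actions of discrete groups on nonpositively curved spaces*, Math. Ann. 306 (1996).

[OAI26] OpenAI, *An Artin group with no geometric CAT(0) action*, preprint, September 2026, github.com/openai/math.

[Squ87] C. Squier, *On certain 3-generator Artin groups*, Trans. Amer. Math. Soc. 302 (1987).

[vdL83] H. van der Lek, *The homotopy type of complex hyperplane complements*, PhD thesis, Nijmegen, 1983.
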